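\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\textbf{Remark}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}

\newcommand{\empha}[1]{\textbf{\emph{#1}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}

\begin{document}
\title{Weak Approximation at All Places over Function Fields of Curves over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K=k(C)$ be the function field of a curve over a finite field
$k$ of any characteristic, and let $X$ be a smooth projective
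$K$-variety. Suppose that $|k|$ exceeds a bound depending only on
the genus of $C$ and on the dimension and height of $X$. We prove:
(1) if $X$ is a del Pezzo surface of degree $2$, $3$ or $4$, then
$X(K)$ is dense in the Brauer--Manin set; (2) if $X$ is a cubic
hypersurface of dimension $\ge 3$, then $X(K)$ is dense in the set
of all adelic points. Places of bad reduction are included, and no
rational point is assumed to exist. Both results follow from a
criterion for separably rationally connected varieties. We also
show: (3) if the cubic in (2) has a smooth model in $\PP^N\times C$,
then it suffices that $|k|$ be odd and greater than $10$.
\end{abstract}

\tableofcontents

\

\noindent{\bf Convention.} Varieties are geometrically integral. An
\empha{SRC variety} is a smooth, projective, separably rationally
connected variety of dimension $\ge 2$. A field is \empha{PAC} if
every variety over it has a rational point.

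\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over a
field $k$, and let $K=k(C)$. For a projective $K$-variety $X$ we
give $X(\Ad_K)=\prod_vX(K_v)$ the product of the $v$-adic
topologies. When $k$ is finite, the reciprocity law confines $X(K)$
to the closed subset $X(\Ad_K)^{\Br}$ of points orthogonal to
$\Br(X)$. Conjectures of Colliot-Th\'el\`ene and Sansuc (for
surfaces) and of Colliot-Th\'el\`ene (in general) lead one to expect
a positive answer to the following question.

\begin{prob}\label{prob}
Let $k$ be finite and let $X$ be an SRC variety over $K$. Is $X(K)$
dense in $X(\Ad_K)^{\Br}$?
\end{prob}

Over an algebraically closed field $k$, rational points exist by
\cite{GHS} and \cite{dJS}, and weak approximation at places of good
reduction is due to Hassett and Tschinkel \cite{HT}. Tian \cite{Ti1}
treated all places for cubic hypersurfaces, in characteristic other
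than $2$, $3$, $5$. For recent results at all places of real and
complex curves, see \cite{Wu} and its references. A proof for all
SRC varieties has been announced by Starr and Tian (see \cite{CaT}).

Hu \cite{Hu} proved weak approximation at places of good reduction
when $k$ is an \emph{infinite} algebraic extension of a finite field
and $X(K)\neq\emptyset$. Over a finite field his method needs a lower
bound on $|k|$ that grows with the approximation data. He removed
this dependence for cubics with a rational point: he obtained
approximation to order zero at places of good reduction if $|k|>10$,
and to any order at one such place for surfaces with $|k|>47$ in
characteristic $\ge 5$. Tian and Zhang \cite{TZ} extended the latter
result to any finite set of places of good reduction. Browning and
Vishe \cite{BV} treated all places for cubics of dimension $\ge 6$
over $k(t)$, in characteristic $\ge 5$. The Hasse principle is better
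understood, through \cite{Ti1}, the local-global theorems for
zero-cycles in \cite{Ti2} and \cite{TX}, and the
Cassels--Swinnerton-Dyer conjecture for surfaces \cite{AS}.

In this paper we work over a finite field and approximate at all
places at once. We regard del Pezzo surfaces of degree $2$, $3$, $4$
as subvarieties of $\PP(1,1,1,2)$, $\PP^3$, $\PP^4$. We say that $X$
has \empha{height at most $b$} if the coefficients of its equations
can be taken to be functions of degree $\le b$ on $C$. Our main
results are as follows.

\begin{thm}\label{thm1}
For all $g$ and $b$ there is a constant $q_0$ with the following
property. Let $k$ be a finite field with $|k|>q_0$, let $C$ have
genus $g$, and let $X$ be a del Pezzo surface of degree $2$, $3$ or
$4$ over $K$ of height at most $b$.

Then $X(K)$ is dense in $X(\Ad_K)^{\Br}$.
\end{thm}

\begin{thm}\label{thm2}
For all $g$, $b$ and $N\ge 4$ there is a constant $q_0$ with the
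following property. Let $k$ be a finite field with $|k|>q_0$, let
$C$ have genus $g$, and let $X\subseteq\PP^N_K$ be a smooth cubic
hypersurface of height at most $b$.

Then $X(K)$ is dense in $X(\Ad_K)$.
\end{thm}

The bound $q_0$ depends neither on the places nor on the order of
approximation. The proofs use only two geometric properties of these
varieties, stated as (A) and (B) in \S\ref{ssAB}. So we also obtain
a general statement.

\begin{thm}\label{thm3}
Let $X$ be an SRC variety over $\mathbb{F}_q(C)$ satisfying
$(\mathrm{A})$ and $(\mathrm{B})$. Then Problem$\;\ref{prob}$ has a
positive answer for $X$ over $\mathbb{F}_{q^n}(C)$ for all but
finitely many $n$.
\end{thm}

For the models considered in \cite{Hu}, Theorem$\;$4, the bound can
be made explicit.

\begin{thm}\label{thm4}
Let $|k|$ be odd and greater than $10$. Let
$\cX\subseteq\PP^N_k\times_kC$ be a smooth closed subvariety whose
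generic fiber $X$ is a smooth cubic hypersurface. Assume that
$N\ge 4$, or that $N=3$ and the geometric monodromy group of the
$27$ lines is $W(E_6)$.

Then $X(K)$ is dense in $X(\Ad_K)$.
\end{thm}

These results do not settle Problem$\;$\ref{prob}. The constant $q_0$
is not explicit and depends on the height, and we do not know
property (A) for general SRC varieties, or even for del Pezzo
surfaces of degree $1$.

The proof has three parts. In \S3 we show that any two sections with
given jets are connected by deformations and by attaching rational
curves. In \S4 we deduce that the Brauer--Manin condition yields a
geometrically irreducible family of such sections. In \S5 we use (A)
to reduce all approximation problems on $X$ to one of bounded size.

The degeneration of multisections in \S3 is that of \cite{GHS} and
\cite{dJS}. The existence statement in Proposition$\;$\ref{connected}
is the geometric weak approximation mentioned above, and we claim no
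priority for it. Passing from connected to irreducible families by
adding teeth is an idea found in \cite{KT}. The use of birational
involutions and of parametrizations with irreducible fibers goes back
to Swinnerton-Dyer \cite{SD}; see \cite{DSW} for degree $2$.

\section{Basic Notions}

In \S\S2--4 the field $k$ is perfect and $X$ is an SRC variety over
$K$. We extend $X$ to a smooth projective family $\cX_U\to U$ with
SRC fibers over a dense open subset $U\subsetneq C$, which we are
free to shrink. We put $S=C\setminus U$.

\subsection{Models}

A \empha{model} of $X$ is a smooth separated morphism $\cX\to C$ of
finite type which extends $\cX_U$ and has geometrically irreducible
fibers. It need not be proper over $S$.

Let $\cY\to E$ be smooth and let $f$ be a section over a Cartier
divisor $D=\{\delta=0\}$. The \empha{dilatation} of $\cY$ along $f$ is
the smooth $E$-scheme obtained by substituting $u=u(f)+\delta a$ in
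\'etale coordinates $u$. It equals $\cY$ off $D$, and its sections are
the sections of $\cY$ that agree with $f$ over $D$.

\begin{lemma}\label{models}
Let $R$ be a normal noetherian henselian local $k$-algebra and let
$D\supseteq S_R$ be a relative effective divisor on $C_R$. Let $E$ be
the henselization or the completion of $C_R$ along $D$, and let $f$
be a section of $\cX_U$ over $E\setminus D$.

$(\mathrm{i})$ After enlarging $D$ without changing the support of its
closed fiber, there is a smooth separated $\cY\to C_R$, equal to
$\cX_U$ off $D$ and with affine spaces as fibers over $D$, such that
$f$ extends to a section of $\cY$ over $E$.

$(\mathrm{ii})$ Let $\cY$ be any smooth extension of $\cX_U$ across $D$
to which $f$ extends. Let $\cY'$ be another extension of finite type,
to which $f$ extends over an open subset $E'\subseteq E$. For
$n\gg0$, the birational map from the dilatation of $\cY$ along
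$f|_{nD}$ to $\cY'$ is regular at all points over $D\cap E'$.
\end{lemma}
\begin{proof}
(i) We work at one closed point of $D$. Let $O\subseteq O'$ be the
local rings of $C_R$ and $E$ there. The map $f$ sends the generic
point of the closed fiber into a chart
$\{P(u,w)=0,\ Q(u,w)\neq0\}$ of $\cX_U$, where $u=(u_1,\dots,u_d)$ and
$P_w$ is invertible. Enlarging $D=\{\delta=0\}$, we may assume that
$f$ is an $O'[1/\delta]$-point of this chart. Choose $(u^0,w^0)$ over
$O[1/\delta]$ congruent to $f$ modulo $\delta^m$, and substitute
\[
u=u^0+\delta^na\,,\qquad w=w^0+\delta^n(a'-P_w^{-1}P_u\cdot a)\,,
\]
the derivatives being taken at $(u^0,w^0)$. For $m\gg n\gg0$, both
$P/(\delta^nP_w(u^0,w^0))$ and $Q/Q(u^0,w^0)$ become polynomials over
$O$, congruent modulo $\delta$ to $a'$ and $1$ respectively. They
define a smooth $O$-scheme with affine spaces as fibers over $D$, and
$f$ has integral coordinates on it. Glue this scheme to $\cX_U$.

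(ii) Work in affine charts of $\cY$ and $\cY'$ around a point of $f$.
There is a function $Q$ on the first chart, with $Q(f)=\delta^e$,
such that $\{\delta Q\neq0\}$ lies in the second. So each coordinate
on the second chart has the form $c=Q_1/(\delta Q)^m$. On the
dilatation, $Q$ and $Q_1$ are congruent modulo $\delta^n$ to their
values at $f$. As $c(f)$ is regular, so is $c$ for $n\gg0$.
\end{proof}

Taking $R=k$, we see that for any points $x_v\in X(K_v)$, $v\in S$,
there are models for which $\cX(\widehat{\cO}_v)$ is an arbitrarily
small neighborhood of $x_v$.

\subsection{A family of rational curves}

The next lemma is a consequence of a theorem of Koll\'ar and Szab\'o;
compare \cite{TX}, \S3.

\begin{lemma}\label{family}
After shrinking $U$, there is a family $W$ over $k$ of very free maps
$h$ from $\PP^1$ to the fibers of $\cX_U$, open in the scheme of all
such maps and stable under reparametrization, such that:

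$(\mathrm{i})$ the smooth map $W\to\cX_U\times_U\cX_U$,
$h\mapsto(h(0),h(1))$, has geometrically irreducible generic fiber;

$(\mathrm{ii})$ the map $W\to\cX_U$, $h\mapsto h(0)$, is surjective.
\end{lemma}
\begin{proof}
It suffices to work over $K$. Let $F$ be the perfect closure of
$K(X\times X)$. Call a component of the scheme of very free maps to
$X$ \emph{good} if it satisfies (i). Its generic fiber is smooth and
irreducible, so it is good as soon as this fiber receives a morphism
from an $F$-variety.

By \cite{KoSz}, Theorem$\;$16, any finite set of closed points of an
SRC variety of dimension $\ge3$ over a perfect field lies on all
members of a geometrically irreducible family of very free rational
curves. Apply this over $F$ (to $X\times\PP^1$ if $\dim X=2$), to the
two tautological points and a closed point $P$ of $X$. We get a good
component with a member through $P$.

Let $W_1$, $W_2$ be good. The unions of a member of $W_1$ and a
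member of $W_2$, glued at one point, form an irreducible family. Their
smoothings lie in one component $W_3$, which covers every point
covered by $W_1$ or $W_2$. Over $F$, take a member of $W_1$ through
both tautological points and attach a member of $W_2$ at the first,
by means of a constant component. These curves form a geometrically
irreducible family of unobstructed two-pointed stable maps, so $W_3$
is good. We conclude by noetherian induction.
\end{proof}

Let $\overline W$ be the closure of $W$ in the space of two-pointed
stable maps to the fibers. We call its members \empha{bridges}. By
Zariski's connectedness theorem, the proper map
$\overline W\to\cX_U\times_U\cX_U$ has geometrically connected fibers.
The fiber over $(y,y)$ contains \empha{trivial bridges}, consisting of
a constant component that carries both marked points, with a member
of $W$ attached.

\subsection{The properties (A) and (B)}\label{ssAB}

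The following is a birational variant of a notion of Gromov
\cite{Gro}.

\begin{defn}
Let $Y$ be a smooth variety over a field. A \empha{spray} is a
rational map $s:Y\times\Aff^m\dashrightarrow Y$ which is defined at
the generic point of $Y\times\{0\}$ and satisfies $s(y,0)=y$. It is
\empha{dominating at $y$} if it is regular at $(y,0)$ and $s(y,\cdot)$
is smooth at $0$. We say that $Y$ \empha{has sprays} if every point
admits a spray dominating at it.
\end{defn}

Sprays are composed by the rule $s's(y,a,a')=s'(s(y,a),a')$.

Let $M$ be the dual of the lattice $\Pic(X_{K^s})$, let
$G=\mathrm{Gal}(K^s/\bar k(C))$, and let $\Lambda=M_G$ be the group of
coinvariants. This is a finitely generated
$\mathrm{Gal}(\bar k/k)$-module. Over an algebraically closed field
containing $k$, a \empha{tree} is a map from a connected nodal curve
of genus $0$ to a fiber of $\cX_U$. Taking degrees of line bundles
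gives each tree $t$ a class $[t]\in\Lambda$. Let $\Theta(U)$ be the
abelian group generated by the trees, with the relations that members
of a connected family are equal and that $t\cup t'=t+t'$.

\medskip
(A) For every field $F\supseteq K$ such that $X(F)$ is Zariski dense,
$X_F$ has sprays.

\smallskip
(B) Over every algebraically closed field containing $k$, the map
$\Theta(U)\to\Lambda$ is bijective for all sufficiently small $U$.

\section{Sections with Prescribed Jets}

\subsection{Deformations of combs}

Let $\Gamma$ be a connected projective nodal curve over an
algebraically closed field, and let $D$ be a finite set of smooth
points. A \empha{fibration} is a smooth separated morphism
$\cY\to\Gamma$ of finite type which is projective with SRC fibers off
$D$. In families of fibrations, $D$ is taken finite over the base.

A \empha{nodal section} is a map $\tau:\widetilde\Gamma\to\cY$ from a
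connected projective nodal curve of the same arithmetic genus as
$\Gamma$, such that $\widetilde\Gamma\to\Gamma$ is an isomorphism over
a dense open set containing $D$. If $\Gamma$ is smooth, this is a
section, the \empha{handle}, with trees attached.

Let $\Pi(\cY)$ be the set of nodal sections modulo deformation in
connected families and removal of trees attached at one point. For a
model $\cX$, let $T(\cX)$ be the set of pairs $(\tau,\lambda)$, with
$\tau$ a nodal section over $\bar k$ and $\lambda\in\Lambda$, modulo
deformation and the relation
\[
(\tau\cup t,\,\lambda)\sim(\tau,\,\lambda+[t])\,.
\]
Thus $T(\cX)/\Lambda=\Pi(\cX_{\bar k})$, and $\mathrm{Gal}(\bar k/k)$
acts on $T(\cX)$ with open stabilizers. These sets do not change when
the algebraically closed field is enlarged.

We recall the standard facts on combs (\cite{GHS}, Lemmas$\;$2.5 and
2.6; \cite{HT}, Proposition$\;$24; \cite{Hu}, \S3.3). We apply them to
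$\tau$ viewed as a section of $\cY\times_\Gamma\widetilde\Gamma$.
Attach to $\tau$ a set $A$ of very free vertical curves, the
\empha{teeth}, at distinct smooth points off $D$. Let $\mathscr{V}$ be
the sheaf of rational sections of $\tau^*T_{\cY/\Gamma}$ with at most
simple poles at these points, in the directions of the teeth. If
$H^1(\mathscr{V})=0$, we call $A$ \empha{sufficient}. In any family of
fibrations, the deformation space of the comb $\tau+A$ is then smooth
over that of $\widetilde\Gamma\to\Gamma$. For any divisor $D'$ of
smooth points, enough general teeth make $\mathscr{V}(-D')$ globally
generated with $H^1=0$. The comb can then be smoothed, and its
deformations map smoothly to the jets along $D'$.

\begin{lemma}\label{generize}
Let $\cY\to\Gamma\to Z$ be a family of fibrations over a noetherian
scheme, and let the geometric point $\eta$ specialize to the geometric
point $z$. Assume that $\Gamma\to Z$ is smooth, or that $Z$ is the
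spectrum of a discrete valuation ring and $\Gamma_\eta$ is smooth.

Then there is a unique map $\gamma:\Pi(\cY_z)\to\Pi(\cY_\eta)$ such that
$\gamma[\tau_z]=[\tau_\eta]$ whenever $\tau_z$ deforms to $\tau_\eta$.
The same holds for $T$ in a family of models, if the classes of trees
are taken in one group $\Lambda$ and are constant in families.
\end{lemma}
\begin{proof}
Let $A$ be sufficient for $\tau$, and let $\mathrm{Def}(\tau+A)$ be a
strictly henselian versal deformation space. We claim that its fiber
over $\eta$ is nonempty and connected. In the first case the space is
smooth over $Z$. In the second it is smooth over a product of schemes
$x_1\cdots x_m=c$ with $c\neq0$, one for each node of $\Gamma_z$. It is
then flat, with reduced special fiber and smooth generic fiber. So it
stays normal and local, hence irreducible, after any finite extension
of the valuation ring. This proves the claim.

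Let $\gamma(\tau)$ be the class of any member of this fiber. Teeth are
free curves, so they follow every deformation of the curve to which
they are attached. Hence two disjoint sufficient sets $A$, $A'$ give
the same class as $A\cup A'$, and $\gamma(\tau)$ is well defined. For
the same reason $\gamma(\tau)=[\tau_\eta]$ whenever $\tau$ deforms to
$\tau_\eta$.

Let a tree $t$ be attached to $\tau$. Put enough teeth $A'$ on $t$ that
$t+A'$ follows every deformation of its point of attachment. Put enough
teeth $A$ on $\tau$ that $A$ is sufficient for $\tau$ and $A\cup A'$ is
sufficient for $\tau\cup t$. The resulting comb deforms to a
deformation of $\tau+A$ with a tree attached. So
$\gamma(\tau\cup t)=\gamma(\tau)$.

Finally, let $\tau'$ be a generization of $\tau$ in the fiber over $z$.
With the deformed teeth attached, it is a point of
$\mathrm{Def}(\tau+A)$, and by flatness it deforms into the fiber over
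$\eta$. So $\gamma(\tau')=\gamma(\tau)$, and $\gamma$ is constant in
connected families. It is unique because every class has a member that
deforms. For $T$, subtract the classes of the teeth throughout.
\end{proof}

By uniqueness, $\gamma$ is compatible with base change, with
composition of specializations, and with Galois actions.

\begin{remark}\label{rational}
Let $\Gamma$ be smooth. Consider a rational section of a family of
fibrations over a regular curve, which is regular along $D$ and at the
generic point of each fiber. By stable reduction it becomes a family
of nodal sections after a finite base change. Consequently, let
$\cY'\dashrightarrow\cY$ be a map of families of fibrations which is
the identity off a divisor $D'\supseteq D$ and is regular over $D$.
Then it induces maps on the sets $\Pi$, and these commute with
$\gamma$.
\end{remark}

\subsection{Connectedness of the space of sections}

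\begin{prop}\label{connected}
Let $k$ be algebraically closed and let $\cX$ be a model. Then
$\Pi(\cX)$ has exactly one element. Equivalently, $T(\cX)$ is a single
$\Lambda$-orbit.
\end{prop}
\begin{proof}
We must produce a section, and show that any two sections $\sigma$,
$\sigma'$ have the same class. Spread the data out over a finitely
generated $\mathbb{Z}$-algebra. By Lemma$\;$\ref{generize} we may then
assume that $k=\overline{\mathbb{F}}_p$.

We use a theorem of Moret-Bailly (\cite{MB}, Th\'eor\`eme$\;$1.3). Let
$V$ be a smooth variety over a global field. At each of finitely many
places, fix a nonempty Galois-stable open set of points of $V$ over a
finite Galois extension of the completion. Then $V$ has a point over a
finite separable extension all of whose conjugates lie in these sets.

\smallskip
\emph{Step 1: there is a finite separable cover $\pi:\Gamma\to C$ such
that $\cX_\Gamma$ has a section and, if $\sigma$ and $\sigma'$ are
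given, $[\pi^*\sigma]=[\pi^*\sigma']$.}

For the existence of a section, apply the theorem to $X$ and the sets
of integral points of $\cX$ at $S$. Now let $\sigma$, $\sigma'$ be
given. For $v\in S$, call $h\in W(\overline{K_v})$ \emph{small} if it
maps the closed unit disc into one residue class of $\cX$. This is an
open condition.

Evaluation at $0$ is smooth and surjective and $X$ is proper. So some
quasi-compact open subset of the analytic space of $W_{K_v}$ maps onto
$X$. One rescaling of the parameter makes small all of its members
for which $h(0)$ is integral. On a quasi-compact set, Hensel's lemma
for the smooth map $h\mapsto(h(0),h(1))$ holds with a uniform radius.
Hence there is an $n$ with the following property: if
$y,y'\in\cX(\widehat\cO_v)$ agree to order $n$, then there are small
$h$, $h'$ with $h(0)=y$, $h'(0)=y'$ and $h(1)=h'(1)$.

The space of $n$-jets of $\cX$ along $S$ is irreducible. After adding
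teeth and smoothing, we may therefore assume that $\sigma$ and
$\sigma'$ have the same $n$-jets, and that both are general points of
$X$. By Lemma$\;$\ref{family} (i), the smooth $K$-scheme
\[
V=\{(h,h')\in W_K\times_KW_K\,:\,h(0)=\sigma,\ h'(0)=\sigma',\ h(1)=h'(1)\}
\]
is then geometrically irreducible. The theorem gives a point of $V$
over some $k(\Gamma)$ which is small at all places above $S$. The two
maps $\Gamma\times\Aff^1\dashrightarrow\cX$ are regular outside
finitely many points, and none of these lies over $S$. By
Remark$\;$\ref{rational} they connect $\pi^*\sigma$ to $\pi^*\sigma'$,
through nodal sections whose trees lie over a finite subset of
$\Gamma$.

\smallskip
\emph{Step 2: moving the cover.}

Let $r=\deg\pi$ and let $\varphi:\Gamma\to\PP^1$ be a general map of
large degree. A dimension count shows that $(\pi,\varphi)$ maps
$\Gamma$ birationally onto a nodal curve
$\Gamma'\subseteq C\times\PP^1$, with nodes over points of $C$ outside
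any given finite set. At each node, join the two values of a nodal
section of $\cX_\Gamma$ by a bridge. This gives a nodal section of
$\cX_{\Gamma'}$. The bridges with given ends form a proper connected
family, so connected families lift to connected families. For
$\pi^*\sigma$ and $\pi^*\sigma'$ we may use trivial bridges. Hence the
conclusions of Step 1 hold over $\Gamma'$.

We have $\cO(\Gamma')=L\boxtimes\cO(r)$ with $\deg L$ large. Write $L$
as a product of $r$ very ample line bundles. Then $\Gamma'$ is linearly
equivalent to a union $\Gamma_0$ of $r$ distinct graphs of maps
$C\to\PP^1$. We choose $\Gamma_0$ to be smooth above $S$ and to avoid
the nodes of $\Gamma'$. The geometric generic member $\Gamma_\Omega$ of
the pencil $\mathcal{G}$ spanned by $\Gamma'$ and $\Gamma_0$ is then
smooth. The pullbacks of $\sigma$ and $\sigma'$ are defined on the
whole pencil. By Lemma$\;$\ref{generize}, the conclusions of Step 1
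hold over $\Gamma_\Omega$.

\smallskip
\emph{Step 3: returning to $C$.}

It remains to construct a map $c:\Pi(\cX_{\Gamma_\Omega})\to\Pi(\cX)$
which sends the pullback of each section to the class of that section.
Fix a component $C_1\cong C$ of $\Gamma_0$ and a valuation of $\Omega$
centered at the member $\Gamma_0$.

Let $Z$ be a normal integral scheme dominating the base of the pencil,
with fiber $Z_0$ over $\Gamma_0$. Let
$f:\mathcal{G}_Z\dashrightarrow\cX$ be a rational map over $C$. Assume
that $f$ is regular at the generic point of $\{z\}\times C_1$ for all
$z\in Z_0$, and regular above $Z^\circ\times S$ for a dense open subset
$Z^\circ\subseteq Z$.

Let $z\in Z_0$ and let $R$ be the strict henselization of $Z$ at $z$.
The map $\mathcal{G}_R\to C_R$ is \'etale along $C_1$, away from the
singular points of $\Gamma_0$. So we may regard $f$ as a rational map
on the henselization of $C_R$ along any relative divisor
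$D\supseteq S_R$ whose closed fiber avoids the images of these points.
Call a smooth separated extension $\cY\to C_R$ of $\cX_U$ across such
a $D$ \emph{admissible} if
\begin{itemize}
\item $f$ is a section of $\cY$ over this henselization, and
\item $\cY\dashrightarrow\cX$ is regular above $Z^\circ\times S$.
\end{itemize}
Admissible extensions exist by Lemma$\;$\ref{models}.

The restriction $f_z$ of $f$ to $\{z\}\times C_1$ need not be a section
of $\cX$, but it is a section of $\cY_z$. Let $c_z(f)\in\Pi(\cX)$ be the
image of $\gamma[f_z]$, taken at the geometric generic point of $Z$. By
Lemma$\;$\ref{models} (ii), any two admissible extensions are dominated
by a third in the sense of Remark$\;$\ref{rational}. So $c_z(f)$ does
not depend on $\cY$.

Let $\zeta\in Z_0$ specialize to $z$. Then $\cY$ remains admissible at
$\zeta$, and $\gamma[f_z]=[f_\zeta]$ by Remark$\;$\ref{rational}. Hence
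$c_\zeta(f)=c_z(f)$, and \emph{$c_z(f)$ is locally constant on $Z_0$.}

A section $f$ of $\cX_{\Gamma_\Omega}$ is defined over a finite
extension of the function field of the base of the pencil. Take for
$Z$ the spectrum of its valuation ring, and put $c(f)=c_z(f)$. If $f$
is the pullback of $\sigma$, then $\cX$ itself is admissible, so
$c(f)=[\sigma]$.

Now let $f$ come from a family of nodal sections over a smooth
irreducible $\Omega$-curve $B$, with handles $f_b$. Take for $Z$ a
normal projective model of $B$ over such a valuation ring, and let
$Z^\circ=B$. After blowing up and normalizing $Z$, we may assume that
the closure of the graph of $f$ in a compactification of $\cX$ has
one-dimensional fibers over $Z$. By Zariski's main theorem, $f$ is then
regular at the generic point of each $\{z\}\times C_1$. If $b\in B$
specializes to $z$, an admissible extension at $z$ restricts to one for
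$f_b$. Since $\gamma$ factors through the fiber over $b$,
Remark$\;$\ref{rational} gives $c(f_b)=c_z(f)$. As $Z_0$ is connected,
$c(f_b)$ does not depend on $b$. So $c$ is defined on
$\Pi(\cX_{\Gamma_\Omega})$, as required.
\end{proof}

\section{Galois Invariant Families of Sections}

\begin{prop}\label{descent}
Let $k$ be a perfect PAC field and assume $(\mathrm{B})$. Let $\cX$ be
a model, with $U$ small enough for $(\mathrm{B})$ and for
Lemma$\;\ref{family}$. If $T(\cX)$ has a Galois invariant element, then
the sections of $\cX$ over $k$ are Zariski dense in $X$.
\end{prop}
\begin{proof}
Let $\pi_0$ be the set of connected components of the space of nodal
sections over $\bar k$. We first find an invariant element of $\pi_0$.

For a tree $t$, let $e_t[\tau]$ be the component of the curve obtained
by joining $\tau$ to $t$ by a bridge in the fiber of $t$. The choices
form a proper connected family. So $e_t$ is a well-defined operator on
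$\pi_0$, and it is constant in connected families of trees. These
operators commute. Write $e_0$ for the operator of a constant tree.
Using a trivial bridge, we find
\[
e_0[\tau\cup t]=e_t[\tau]\,,\qquad\text{and hence}\qquad
e_0\,e_{t\cup t'}=e_t\,e_{t'}\,.
\]
Let $\pi_0'$ be the set obtained from $\pi_0$ by inverting all the
$e_t$. Then $t\mapsto e_te_0^{-1}$ is an action of $\Theta(U)=\Lambda$
on $\pi_0'$, and $(\tau,\lambda)\mapsto\lambda\cdot[\tau]$ is a Galois
equivariant map $T(\cX)\to\pi_0'$. So $\pi_0'$ has an invariant
element. Each $e_t$ and each element of $\pi_0$ has finitely many
conjugates. Applying a suitable invariant product of the $e_t$, we get
an invariant element of $\pi_0$.

Let $\Sigma$ be the set of irreducible components of the smooth
$\bar k$-scheme of sections $\sigma$ with
$H^1(\sigma^*T_{\cX/C}(-p))=0$ for general $p\in C$. Every
$V\in\Sigma$ sweeps out a dense subset of $\cX$. The smooth map
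$W\to\cX_U$ has geometrically irreducible generic fiber, so the combs
with handle in $V$ and one tooth from $W$ form an irreducible family.
They are unobstructed, and their smoothings lie in one component
$V+W\in\Sigma$. Let $\Sigma_\infty$ be the direct limit of $\Sigma$
under $V\mapsto V+W$.

Given a nodal section $\tau$, attach $m$ teeth from $W$ so that the
comb is unobstructed and smooths into some $V\in\Sigma$. This is
possible by Lemma$\;$\ref{family} (ii). Send $\tau$ to the element of
$\Sigma_\infty$ given by $V$ at stage $m$. As in
Lemma$\;$\ref{generize}, comparing two sets of teeth with their union
shows that this element is well defined, and deforming the teeth shows
that it is constant in connected families. We obtain an equivariant map
$\pi_0\to\Sigma_\infty$.

Thus $\Sigma_\infty$ has an invariant element. At a late enough stage it
is represented by an invariant $V\in\Sigma$. This $V$ is a $k$-variety,
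so $V(k)$ is dense in it.
\end{proof}

Write $\Br_1(X)$ for the kernel of $\Br(X)\to\Br(X_{K^s})$.

\begin{prop}\label{brauer}
Let $k$ be finite and let $(x_v)\in X(\Ad_K)$ be orthogonal to
$\Br_1(X)$. Let $\cX$ be a model with $x_v\in\cX(\widehat\cO_v)$ for all
$v\in S$. Then $T(\cX)$ has a Galois invariant element.
\end{prop}
\begin{proof}
Let $\mathbb{T}$ be the $K$-torus with cocharacter group $M$. By the
descent theorem of Colliot-Th\'el\`ene and Sansuc, $(x_v)$ lifts to an
adelic point of a universal torsor $\cT\to X$ under $\mathbb{T}$. (See
\cite{CTS} and \cite{Sko}, \S6.1. The arithmetic input there is
Poitou--Tate duality for tori, which holds over every global field.)

A morphism of models induces an equivariant map on $T$. So we may
enlarge $S$ and dilate $\cX$ along the $x_v$. We thus assume that
$\mathbb{T}$ and $\cT$ extend over $U$ and $\cX_U$. For $v\in S$, choose
a locally closed subscheme of $\cT$ which is \'etale over $X$ and has a
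$K_v$-point above $x_v$. If the dilatation is deep enough, Hensel's
lemma provides on this subscheme a lift
$\rho_v(\sigma)\in\cT(O[1/t_v])$ of each $\sigma\in\cX(O)$. Here $t_v$
is a local parameter, and the lift is functorial in the henselian local
ring $O$ over $\cO_{C,v}$. For $v\in U$, let $\rho_v(\sigma)$ be any
integral lift over the strict henselization.

Let $\Omega\supseteq k$ be algebraically closed and put $F=\Omega(C)$.
Algebraic extensions of $F$ are $C_1$-fields. Over them all
$\mathbb{T}$-torsors are trivial, and every point of $\mathbb{T}$ is a
norm from a splitting field. At a place $v$ of $F$, the Kottwitz
homomorphism (\cite{Kot}, \S7; \cite{PR}, \S2) gives a map
$\kappa_v:\mathbb{T}(F_v)\to\Lambda$. It sends the norm of
$a'\in M\otimes F'^{\times}$, for a splitting field $F'/F_v$, to the
class of the valuation of $a'$. Principal divisors have degree $0$, so
$\sum_v\kappa_v$ vanishes on $\mathbb{T}(F)$. For a section $\sigma$
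with a lift $\tilde\sigma\in\cT(F)$, the element
\[
\iota(\sigma)=\sum_v\kappa_v\big(\tilde\sigma/\rho_v(\sigma)\big)\in\Lambda
\]
therefore does not depend on $\tilde\sigma$. For a nodal section we add
the classes of its trees. We fix the sign of the type of $\cT$ so that,
in the split case, $\iota$ computes degrees of line bundles.

{\bf Claim.} $\iota$ is constant in connected families.

It suffices to consider a nodal section $\tau$ over the integral
closure $R$ of a strictly henselian discrete valuation ring in an
algebraic closure $\Omega$ of its fraction field. Let $\xi$ be the
generic point of the closed fiber of $C_R$. The valuation of
$\tilde\sigma$ at $\xi$ lies in $M^G\otimes\mathbb{Q}$. Multiplying by a
constant in $M^G\otimes\Omega^\times$, we make $\tilde\sigma$ integral
at $\xi$. It then specializes to a lift of the special handle. For each
closed point $p$ of the closed fiber, we compare the contribution of
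$p$ with the total contribution of the points specializing to $p$.

If $p\in U$, the torus splits over the henselization at $p$. The two
contributions agree by conservation of the degree of a line bundle.

If $p\in S$, consider $a=\tilde\sigma/\rho_p(\tau)$ over the fraction
field of the henselization of $C_R$ at $p$. This point is integral at
$\xi$, and it computes all the contributions in question. It is the
norm of a point $a'$ over the local splitting field. Multiplying $a'$ by
a constant in $M\otimes\Omega^\times$, which changes no contribution,
we make $a'$ a unit above $\xi$. The assertion now says that the order
of the reduction of a function equals the number of its zeros and poles
in the residue disc, counted with signs. This is the Weierstrass
preparation theorem, and the claim follows.

Hence $(\tau,\lambda)\mapsto\iota(\tau)+\lambda$ defines a map
$T(\cX)\to\Lambda$. It commutes with $\Lambda$, so it is bijective by
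Proposition$\;$\ref{connected}. It is Galois equivariant, because $\cT$
and the $\rho_v$ for $v\in S$ are defined over $K$ and $K_v$. So the
preimage of $0$ is invariant.
\end{proof}

\section{Proofs of Results over Finite Fields}

\subsection{Reduction to bounded approximation data}

\begin{lemma}\label{sprays}
Let $Y$ be an SRC variety over a field, covered by nonempty open sets
$Y_1,\dots,Y_r$. Let $s_i$ be a spray dominating at all points of $Y_i$.

Then there is a composite $w$ of the $s_i$ with the following property.
For all $i,j$, the map $(y,a)\mapsto(y,\,s_jws_i(y,a))$ restricts to a
smooth morphism $Z_{ij}\to Y\times Y$ on an open set, and every fiber of
this morphism over $Y_i\times Y_j$ has a geometrically irreducible
component.
\end{lemma}
\begin{proof}
We work first over the algebraically closed field of a geometric
generic point $\eta$ of $Y$. For a nonempty composite $w$, the map
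$w(\eta,\cdot):\Aff^l\dashrightarrow Y$ is dominant and separable. Let
$Y_w\to Y$ be the normalization of $Y$ in the function field of
$\Aff^l$. Choose $w$ so that this finite map has the least degree.

The function field of $Y_w\times\Aff^m$ is algebraically closed in that
of $\Aff^l\times\Aff^m$. Hence $s_i$ lifts to a rational map
$s_i':Y_w\times\Aff^m\dashrightarrow Y_{s_iw}$. By normality and
finiteness, $s_i'$ is regular wherever $s_i$ is. The map
$s_i'(\cdot,0):Y_w\to Y_{s_iw}$ lies over $Y$, so it is an isomorphism
by the choice of $w$. If $y'\in Y_w$ lies over $y\in Y_i$, then
$s_i'(y',\cdot)$ lifts the smooth map $s_i(y,\cdot)$. So $Y_w\to Y$ has
an \'etale-local section through every point, and is therefore \'etale.
SRC varieties are simply connected (Koll\'ar; see \cite{Deb},
Corollaire$\;$3.6), whence $Y_w=Y$. This means that
$(y,a)\mapsto(y,w(y,a))$ has geometrically integral generic fiber.

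Now let $(y,x)\in Y_i\times Y_j$. Let $A_y$ be the open subset of affine
space where $s_i(y,\cdot)$ is regular. Let $B_x$ be the component
through $(x,0)$ of the fiber over $x$ of the smooth locus of $s_j$. It
is geometrically irreducible, being smooth and connected with a
rational point. Both $A_y$ and $B_x$ dominate $Y$, the latter by the
first projection. Pull back the smooth locus of
$(y,a)\mapsto(y,w(y,a))$ along $A_y\times B_x\to Y\times Y$. The result
is a geometrically irreducible open subset of the fiber over $(y,x)$,
and the composite map is smooth along it.
\end{proof}

Consider a sequence of SRC varieties $X_n$ over fields $K_n=k_n(C_n)$,
with $k_n$ finite and $|k_n|\to\infty$. Suppose that the genera, the
ambient dimensions, and the degrees and heights of the equations are
bounded. Fix a nonprincipal ultrafilter; ``almost all'' refers to it.
The ultraproduct $k^*$ of the $k_n$ is perfect, and it is PAC by the
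Lang--Weil estimates. The equations define a curve $C^*$ over $k^*$ and
a variety $X^*$ over $K^*=k^*(C^*)$. Every finitely generated subring of
$k^*$ maps to $k_n$ for almost all $n$.

\begin{prop}\label{main}
Assume that $X^*$ is SRC and satisfies $(\mathrm{A})$ and
$(\mathrm{B})$. Then for almost all $n$, the set $X_n(K_n)$ is dense in
the set of adelic points orthogonal to $\Br_1(X_n)$.
\end{prop}
\begin{proof}
Suppose not. For almost all $n$, choose such an adelic point $x_n$
outside the closure of $X_n(K_n)$. A closed point $v$ of $C^*$ comes
from closed points $v_n$ of $C_n$ of the same degree. Expand normalized
coordinates of $x_{n,v_n}$ in a local parameter, and take the
ultraproduct of each coefficient. This gives a point
$x_v^*\in X^*(K^*_v)$.

{\bf Claim.} Let $S$ be large enough, and let $\cX$ be a model of $X^*$
on which $x^*_v$ is integral for all $v\in S$. Then the sections of
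$\cX$ are Zariski dense in $X^*$.

Spread $\cX$ out over $Z=\mathrm{Spec}\,R$, where $R\subseteq k^*$ is
finitely generated and normal, and let $\eta$ be the generic point of
$Z$. Spread out also a splitting cover of the Picard group and line
bundles generating this group. Then the trees in all fibers have
classes in the group $\Lambda$ of $X^*$. By
Proposition$\;$\ref{connected}, $T(\cX_\eta)$ is one orbit of the
finitely generated group $\Lambda$. So the absolute Galois group of
$\eta$ acts on it through a finite quotient $\Delta$. Shrinking $Z$, we
may assume that $\Delta$ is the group of an \'etale cover of $Z$.

For almost all $n$ we have a point $z_n\in Z(k_n)$ whose fiber is a
model of $X_n$. The point $x_n$ is integral on it, since integrality is
a condition on finitely many coefficients. By
Proposition$\;$\ref{brauer}, $T(\cX_{z_n})$ has an invariant element. By
Lemma$\;$\ref{generize}, the decomposition group of $z_n$ in $\Delta$
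then fixes an element of $T(\cX_\eta)$. For almost all $n$, this group
is conjugate to the image of the absolute Galois group of $k^*$. So
$T(\cX)$ has an invariant element, and the claim follows from
Proposition$\;$\ref{descent}.

\smallskip
In particular $X^*(K^*)$ is Zariski dense, so $X^*$ has sprays by (A).
Take $Y_i$, $s_i$, $w$ and $Z_{ij}$ as in Lemma$\;$\ref{sprays}, and put
\[
Y_0=\bigcap_iY_i\,,\qquad s=(s_r\cdots s_1)\,w\,(s_r\cdots s_1)\,.
\]
We use the same letters for the corresponding objects over $K_n$. By
noetherian induction on $Y_i\times Y_j$, the conclusion of
Lemma$\;$\ref{sprays} spreads out over a dense open subset of the curve
over a finitely generated subring of $k^*$. Enlarge $S$ to contain its
complement, and let $S_n\subseteq C_n$ be the corresponding sets. The
Lang--Weil estimates and Hensel's lemma give, for almost all $n$:
\begin{itemize}
\item[(a)] If $v\notin S_n$ and $y,x\in X_n(K_{n,v})$, then
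$x=s_jws_i(y,a)$ for some $i,j$ and some parameter $a$ over $K_{n,v}$.
\end{itemize}

For $v\in S$, choose $i$ with $x_v^*\in Y_i$. By Hensel's lemma there is
an integer $m$ such that any two points $y,x$ agreeing with $x^*_v$ to
order $m$ satisfy $x=s_i(y,a)$ for some $a$. This $m$ is determined by
the valuations at $x_v^*$ of finitely many coordinates, denominators
and Jacobian minors. Hence, for almost all $n$:
\begin{itemize}
\item[(b)] If $v\in S_n$ and $y\in X_n(K_{n,v})$ agrees with $x_{n,v}$
to order $m$, then $x_{n,v}=s_i(y,a)$ for some $i$ and $a$.
\end{itemize}

By the claim, there is a point of $Y_0(K^*)$ which agrees with $x_v^*$
to order $m$ at all $v\in S$. For almost all $n$ it gives a point
$y_n\in Y_0(K_n)$ to which (b) applies at all $v\in S_n$.

Take $y=y_n$ in (a) and (b), and perturb the parameter so that all the
intermediate points lie in $Y_0$. Setting the remaining parameters of
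$s$ equal to $0$, we see the following: at \emph{every} place $v$ of
$K_n$, the point $x_{n,v}$ is a limit of values of the single
$K_n$-rational map
\[
s(y_n,\cdot):\ \Aff^l\dashrightarrow X_n\,.
\]
Affine space satisfies weak approximation. So $x_n$ lies in the closure
of $X_n(K_n)$, a contradiction.
\end{proof}

\subsection{Cubic hypersurfaces and del Pezzo surfaces}

\begin{lemma}\label{propB}
Del Pezzo surfaces of degree $2$, $3$, $4$ and smooth cubic
hypersurfaces of dimension $\ge3$ satisfy $(\mathrm{B})$.
\end{lemma}
\begin{proof}
We take $U$ so that all fibers are of the same type as $X$. A cover of
$\PP^1$ of degree $e$ degenerates to a union of $e$ covers of degree
$1$. So $\Theta(U)$ is generated by maps $\PP^1\to Y$ to fibers $Y$
which are birational onto their images.

Let $Y$ be a del Pezzo surface. Such a curve of anticanonical degree
$\ge2$ moves. A complete one-parameter family of stable maps in which it
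moves has a reducible member. Otherwise a $\PP^1$-bundle over a curve
would map onto $Y$, whose Picard number exceeds $2$. By induction,
$\Theta(U)$ is generated by lines.

The singular fibers of a conic bundle on $Y$ are equal in $\Theta(U)$.
Write $Y$ as a blowup of $\PP^2$, with exceptional curves $E_i$, lines
$L_{ij}$, conics $Q_I$ and, in degree $2$, cubics $C_i$. Up to
permutation of the indices we get the relations
\[
L_{12}+E_2=L_{13}+E_3\,,\quad Q_{12345}+E_5=L_{12}+L_{34}\,,\quad
C_1+E_7=Q_{12345}+L_{16}\,.
\]
They express every line in terms of the $E_i$ and $L_{12}+E_1+E_2$,
which form a basis of $\Pic\,Y$. So the lines define a homomorphism
$M=\Pic\,Y\to\Theta(U)$. The lines in all fibers form an \'etale cover
of $U$, so this map is surjective and invariant under monodromy. It
induces an inverse to $\Theta(U)\to\Lambda$.

Let $Y\subseteq\PP^N$ be a cubic with $N\ge4$, so that
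$\Lambda=\mathbb{Z}$. A rational curve of degree $e\ge3$ has
anticanonical degree $(N-2)e\ge\dim Y+2$, and breaks by bend and break.
A smooth conic breaks inside its plane if this plane lies in $Y$.
Otherwise move the plane in a pencil through the residual line. After
removing common factors from their equation, the residual conics have a
discriminant of degree congruent to $5$ modulo $3$. So one of them is
singular. Thus lines generate $\Theta(U)$. They are all equal, because
the Fano schemes of lines are connected \cite{AK}.
\end{proof}

\begin{lemma}\label{propA}
The varieties of Lemma$\;\ref{propB}$ satisfy $(\mathrm{A})$.
\end{lemma}
\begin{proof}
Let $Y$ be such a variety over a field $F$, with $Y(F)$ dense. Let
$\mathscr{D}$ be the subspace of the generic tangent space spanned by
the derivatives at $a=0$ of all sprays. It is invariant under birational
automorphisms defined over $F$. It suffices to prove two statements.
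\begin{itemize}
\item[(1)] $\mathscr{D}$ is the whole tangent space.
\item[(2)] Given a geometric point $y$ and a dense open set, some
birational automorphism over $F$ is a local isomorphism at $y$ and sends
$y$ into this set.
\end{itemize}
Indeed, by (1) a composite of sprays is dominating on a dense open set,
and by (2) its conjugates cover $Y$.

\smallskip
\emph{Cubics $\{f=0\}\subseteq\PP^N$, $N\ge3$.} No point lies on all
tangent hyperplanes. For otherwise we may assume that
$\partial f/\partial x_0=0$. The other $N$ partial derivatives have a
common zero, which is a singular point in characteristic $\neq3$. In
characteristic $3$ we have $f=cx_0^3+f'(x_1,\dots,x_N)$ with $c\neq0$.
The partial derivatives of $f'$ have a linear syzygy, so they have a
common zero in $\PP^{N-1}$, and again $Y$ is singular. It follows that
projection from any point of $Y$ is separable. So the general line
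through any point of $Y$ is transversal.

Write $o\circ y$ for the third point on the line $oy$. The involutions
$y\mapsto o\circ y$, for general $o\in Y(F)$, give (2).

By \cite{Kol}, $Y$ is unirational over $F$. By L\"uroth's theorem there
is thus a map $h:\PP^1\to Y$ over $F$ with $h'(0)\neq0$. The spray
$h(a)\circ(h(0)\circ y)$ shows that $\mathscr{D}$ has rank $e\ge1$. Let
$L_y\subseteq\PP^N$ be the $e$-plane determined by $\mathscr{D}$ at a
general point $y$. The involution with center $o$ commutes with
projection from $o$, so $L_{o\circ y}$ lies in the span of $o$ and
$L_y$. Since $Y(F)$ is dense, two general spaces $L_y$ meet in dimension
$e-1$. Therefore they all contain one $(e-1)$-plane, or they all lie in
one $(e+1)$-plane. The first case has just been excluded, and the second
gives $e=N-1$. This proves (1).

\smallskip
\emph{Degree $4$.} Blowing up a general $F$-point gives a cubic surface.
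This provides sprays away from the center, and we use two centers.

\smallskip
\emph{Degree $2$.} Let $\phi:Y\to\PP^2$ be the anticanonical double
cover, with involution $o\mapsto\bar o$. For $o\in Y(F)$ outside the
lines and the ramification curve, the blowup of $o$ is a del Pezzo
surface of degree $1$. Let $\beta_o$ be its Bertini involution. It acts
on each integral anticanonical curve through $o$ by
$y\mapsto2\bar o-y$, and by $-1$ on the orthogonal complement of the
canonical class.

The image under $\beta_o$ of the exceptional curve is a rational curve
through $o$. Parametrize it by $h$, with $h'(0)\neq0$ and $h(0)$ outside
the excluded curves. Consider the spray
$s(y,a)=\beta_{h(a)}\beta_{h(0)}(y)$. For general $y$, the point
$\phi(s(y,a))$ lies on the line joining $\phi(\beta_{h(0)}y)$ to
$\phi(h(a))$. This line turns to first order in $a$ about a point other
than $\phi(y)$. So $\mathscr{D}\neq0$.

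Suppose that $\mathscr{D}$ has rank $1$, and let
$\mathscr{L}\subseteq\Omega^1_Y$ be the saturated line bundle
annihilating it. For general $o$, the pullback of $\mathscr{L}$ to the
blowup is still saturated, so it is invariant under $\beta_o$. It is
thus proportional to the canonical class. It has degree $0$ on the
exceptional curve, so it is trivial. This contradicts
$H^0(Y,\Omega^1_Y)=0$ and proves (1).

For (2), let $E$ be the geometric generic anticanonical curve through
$y$. It is integral and smooth at $y$. We claim that $\Pic^0E$ is not
killed by a positive integer. Otherwise the geometric Picard group of
$Y$, of rank $8$, would be spanned over $\mathbb{Q}$ by $K_Y$ and by
lines $\ell_1,\dots,\ell_m$ through $y$, one from each reducible member
of the pencil. We have $\ell_i\cdot\ell_j=1$ for $i\neq j$. The Hodge
index theorem for $\sum\ell_i$ gives $2m(m-2)\le m^2$, so $m\le4$, a
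contradiction.

Hence multiplication by $2$ and by $3$ is nonconstant on $\Pic^0E$. As
$o$ moves on $E$, the point $\beta_o(y)=2\bar o-y$ therefore moves, and
is in general different from $o$. So $o\mapsto\beta_o(y)$ is dominant,
and $\beta_o$ is a local isomorphism at $y$ for general $o$. This proves
(2).
\end{proof}

\begin{proof}[Proof of Theorems$\;\ref{thm1}$, $\ref{thm2}$ and $\ref{thm3}$]
If one of the theorems fails, there is a sequence of counterexamples
with $|k_n|\to\infty$ and with bounded genus, degree and height. For
Theorems$\;$\ref{thm1} and \ref{thm2}, the variety $X^*$ is again a del
Pezzo surface or a smooth cubic. It satisfies (A) and (B) by
Lemmas$\;$\ref{propB} and \ref{propA}. For Theorem$\;$\ref{thm3}, it is
a base change of $X$ and inherits (A) and (B). In
Theorem$\;$\ref{thm2} the geometric Picard group is generated by
$\cO(1)$, so $\Br_1(X)$ consists of constant classes and every adelic
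point is orthogonal to it. In each case we contradict
Proposition$\;$\ref{main}.
\end{proof}

\subsection{Descent to small constant fields}

We descend along quadratic extensions, as in \cite{SD}, \cite{Hu} and
\cite{TZ}.

\begin{lemma}\label{secant}
Let $q>10$ be odd, let $Y\subseteq\PP^N$ be a geometrically integral
cubic hypersurface over $\mathbb{F}_q$ with $N\ge3$, and let
$y\in Y(\mathbb{F}_q)$ be a smooth point. Then some $\mathbb{F}_q$-line
meets $Y$ in $y$ and in two distinct conjugate points.
\end{lemma}
\begin{proof}
Put $y=(1:0:\dots:0)$ and write the equation as $x_0^2f_1+x_0f_2+f_3$.
Since $Y$ is integral, the quartic form $\Phi=f_2^2-4f_1f_3$ is not a
square. We must show that it takes a nonsquare value.

Suppose it does not. On a line where $\Phi\neq0$, write
$\Phi=\Phi_1^2\Phi_2$ with $\Phi_2$ squarefree, and let $\epsilon$ be a
nonsquare. If $\Phi_2$ is not constant, the curve
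$z^2=\epsilon\Phi_2$ has genus $\le1$, so it has at least
$q+1-2\sqrt q>4$ points. At most $4$ of them satisfy $\Phi=0$, a
contradiction. So $\Phi$ is a square on every $\mathbb{F}_q$-line.

Choose a vector $e$ with $\Phi(e)\neq0$ and complete the square:
\[
\Phi(ue+x)=\Phi(e)\Big(\big(u^2+c_1(x)u+c_2(x)\big)^2+c_3(x)u+c_4(x)\Big).
\]
The forms $c_3$ and $c_4$ vanish at all $\mathbb{F}_q$-points and have
degree less than $q$. So they are zero and $\Phi$ is a square, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem$\;\ref{thm4}$]
The hypotheses are preserved by extensions of $k$. For $N=3$ they imply
that $\Br(X)$ consists of constant classes, since
$H^1(W(E_6),\Pic)=0$. By Theorems$\;$\ref{thm1} and \ref{thm2}, the
conclusion holds over the constant extension of degree $2^j$ for large
$j$. So it suffices to deduce it over $K$ from its validity over the
constant quadratic extension $K'$.

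Since $\cX$ is smooth, the singular locus of a fiber is disjoint from
the hypersurface obtained by differentiating the equation along $C$. So
the fibers have isolated singularities and are geometrically integral.
For the same reason, each $x_v\in X(K_v)$ reduces to a smooth point of
its fiber.

There is a transversal $K_v$-line through $x_v$ whose residual
intersection with $X$ is $\mathrm{Spec}(K'\otimes_KK_v)$. If $v$ is
inert, lift a line given by Lemma$\;$\ref{secant}. If $v$ splits, join
$x_v$ to a general $K_v$-point. We obtain a point
$x'_v\in X(K'\otimes_KK_v)$. Given finitely many places, approximate the
$x_v'$ by a point of $X(K')$. The line joining this point to its
conjugate meets $X$ in a third point, which is $K$-rational and close to
each $x_v$.
\end{proof}

\end{document}
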